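\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Waves outside many convex obstacles]{The wave equation outside many strictly convex obstacles, with no pressure condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the plane, we show that waves outside any finite family of strictly convex obstacles with no eclipse satisfy the global Strichartz estimates without loss. Nothing is assumed on the topological pressure. In higher dimension we obtain the same result when the obstacles have a common hyperplane of symmetry, and more generally whenever no trapped ray is tangent to the boundary and the resolvent loses at most a logarithm.
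\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and let $\Theta_1,\dots,\Theta_N\subset\R^d$, $N\ge2$, be disjoint compact convex obstacles whose boundaries are smooth and have positive principal curvatures. In $\Omega=\R^d\setminus\bigcup\Theta_i$ we consider the Dirichlet problem
\begin{equation}\label{lw}
\partial_t^2u-\Delta_Du=0,\qquad (u(0),\partial_tu(0))=(f,g).
\end{equation}
Set $P=\sqrt{-\Delta_D}$ and $\|f\|_{\dot H^\gamma}=\|P^\gamma f\|_{L^2}$. The \emph{global Strichartz estimates without loss} are the inequalities
\begin{equation}\label{str}
\|u\|_{L^p(\R,L^q(\Omega))}\le C\big(\|f\|_{\dot H^\gamma}+\|g\|_{\dot H^{\gamma-1}}\big)
\end{equation}
for the whole non-endpoint Euclidean range
\begin{equation}\label{adm}
2<p\le\infty,\quad 2\le q<\infty,\quad \frac1p\le\frac{d-1}2\Big(\frac12-\frac1q\Big),\quad \gamma=\frac d2-\frac dq-\frac1p .
\end{equation}
We call $(p,q)$ \emph{sharp} if $p<\infty$ and the third condition is an equality. In that case $\gamma=(d+1)(\frac14-\frac1{2q})$.

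For the free space we refer to \cite{Str,KT}. Outside strictly convex obstacles, the estimates hold locally in time by \cite{SS95}. Without trapping, the decay of the local energy makes them global \cite{SS00,Bur03,Met}. With two obstacles or more some rays are trapped, and the best one can expect for $R(\lambda)=(-\Delta_D-(\lambda+i0)^2)^{-1}$ is
\begin{equation}\label{res}
\|\chi R(\lambda)\chi\|_{L^2\to L^2}\le C_\chi\frac{\log\lambda}{\lambda},\qquad \lambda\ge2,\ \chi\in C_c^\infty(\R^d).
\end{equation}
Burq, Guillarmou and Hassell \cite{BGH} discovered, for the Schr\"odinger equation without boundary, that this logarithm is harmless if Strichartz estimates are available on logarithmic time intervals. In this way Lafontaine \cite{Laf22} proved \eqref{str} for $N=2$; this is an ingredient of the nonlinear scattering theorem of \cite{LL}. He then treated $N\ge3$ in $\R^3$ \cite{Laf18} under the two conditions of Ikawa \cite{Ika88}. The first is the \emph{no-eclipse condition}
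\begin{equation}\label{ecl}
\operatorname{Conv}(\Theta_i\cup\Theta_j)\cap\Theta_k=\emptyset\quad\text{for distinct } i,j,k .
\end{equation}
The second is a \emph{pressure condition}: the amplitudes of the reflected waves have to decay faster than their number grows. It allows one to add up their absolute values, and it restricts the result to thin trapped sets.

In dimension two, resolvent estimates no longer require such a condition. Building on \cite{BD}, Vacossin \cite{Vac1,Vac2} proved that \eqref{ecl} implies \eqref{res} when $d=2$. For the Schr\"odinger equation on negatively curved surfaces without boundary, Huang, Sogge, Tao and Zhang \cite{HSTZ} removed the pressure condition from the Strichartz estimates as well, by the bilinear methods of \cite{BHS}; see also \cite{Zha}. Our purpose is to remove it for waves outside obstacles. We also relax \eqref{ecl} to
\begin{equation}\label{T}
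\text{no trapped ray is tangent to }\partial\Omega,
\end{equation}
a ray being trapped if it is bounded in both time directions. That \eqref{T} might be enough was suggested in \cite{Laf18}. It follows from \eqref{ecl}, because a point where a trapped ray grazes $\Theta_k$ lies on a segment joining two other obstacles.

\begin{thm}\label{main}
The estimates \eqref{str} hold for all $(p,q,\gamma)$ as in \eqref{adm} in each of the following cases.
\begin{enumerate}
\item[(a)] $d=2$ and \eqref{ecl} holds.
\item[(b)] $d\ge2$, \eqref{T} holds, and the trapped rays lie in an affine subspace $E\ne\R^d$ such that the normal to $\partial\Omega$ is parallel to $E$ at all points of $E\cap\partial\Omega$ close to the trapped rays.
\item[(c)] $d\ge2$, and \eqref{T} and \eqref{res} hold.
\end{enumerate}
\end{thm}

Two obstacles always fall under (b), with $E$ the line carrying the trapped ray. Ikawa's conditions imply \eqref{res} by \cite{Ika88,Bur04}, so the setting of \cite{Laf18} falls under (c). To our knowledge, it is open whether \eqref{ecl} alone implies \eqref{res} when $d\ge3$, and we do not settle this. Like \cite{Laf22}, we use the Christ--Kiselev lemma, which leaves out $p=2$.

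Write $U(t)=e^{-itP}$. The core of the paper is the following estimate, valid in all dimensions with no assumption on the resolvent.

\begin{thm}\label{log}
Assume \eqref{T}. If $(p,q)$ is sharp, $\chi\in C_c^\infty(\R^d)$ and $\psi\in C_c^\infty(0,\infty)$, then for small $h>0$
\[
\|\chi U(t)\psi(hP)f\|_{L^p(0,|\log h|)L^q}\lesssim h^{-\gamma}\|f\|_{L^2}.
\]
\end{thm}

In \cite{BGH,Laf22,Laf18} such a bound comes from an $L^1\to L^\infty$ estimate, and this is where the pressure enters. We argue differently. After a time $T$, a point source has produced exponentially many fronts, each of exponentially small amplitude. We sort them by direction, in sectors of exponentially small aperture. Within a sector the fronts do not pile up, so the dispersive estimate holds with exponential decay, and the sectors are orthogonal in $L^2$. Waves from distant sectors cross each other transversally. Since a front has thickness $h$, the energy flux identity gains a power of $h$ on their product, and this pays for the number of sectors.

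Separating parallel from transversal interactions is the principle of \cite{BHS,HSTZ}, and we use it in the pointwise form of \cite{BG}. The flux argument replaces the bilinear restriction theorems on which \cite{BHS,HSTZ} rely.

\subsection*{Application}
Case (b) rests on an estimate of the local energy, proved in Section 5.

\begin{thm}\label{flat}
In case {\rm(b)} we have, for all $\chi,\psi$ as above and small $h$,
\begin{equation}\label{LE}
\|\chi U(t)\psi(hP)f\|_{L^2(\R,L^2)}\lesssim|\log h|^{1/2}\|f\|_{L^2}.
\end{equation}
\end{thm}

\begin{cor}\label{sym}
The estimates \eqref{str} hold if the obstacles satisfy \eqref{ecl} and are all symmetric about one hyperplane. This covers, under \eqref{ecl}, any family of balls of $\R^3$ with coplanar centres. They also hold outside any finite family of disjoint balls with collinear centres.
\end{cor}

\section{Reduction of the problem}

Throughout, the letters $\chi$ and $\psi$ denote real functions in $C_c^\infty(\R^d)$ and $C_c^\infty(0,\infty)$, and $U_0(t)=e^{-it|D|}$ is the free group. Unlabelled norms are those of $L^2$.

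\subsection{Integrability of the local energy}

\begin{prop}\label{le}
Let $u=U(t)\psi(hP)f$ with $\|f\|=1$, and let $h_0>0$.
\begin{enumerate}
\item For $h\ge h_0$, $\|\chi u\|_{L^2L^2}\lesssim h^{-\frac{d-1}2}$.
\item There is $R_0$ such that $\|\chi u\|_{L^2L^2}\lesssim1$ for all $h$ if $\chi=0$ on $B(0,R_0)$.
\item The bound \eqref{res} implies \eqref{LE}.
\end{enumerate}
For the free group, {\rm(1)} and {\rm(2)} hold for every $\chi$.
\end{prop}

\begin{proof}
The spectral density of $P$ is $\mathcal E(\lambda)=\frac{2\lambda}\pi\operatorname{Im}R(\lambda)$. By Plancherel's theorem in time and $TT^*$,
\[
\|\chi u\|_{L^2L^2}^2\lesssim\sup_{h\lambda\in\supp\psi}\|\chi\mathcal E(\lambda)\chi\|.
\]
This gives (3). For (1), recall \cite{Wil} that $\mathcal E(\lambda)$ has kernel
\[
(2\pi)^{-d}\lambda^{d-1}\int_{S^{d-1}}e_\omega(x)\overline{e_\omega(y)}\,d\omega,\qquad
e_\omega=\big(1-\chi_0-R(\lambda)[\Delta,\chi_0]\big)e^{i\lambda x\cdot\omega},
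\]
where $\chi_0=1$ near the obstacles. The truncated Dirichlet resolvent is bounded on bounded subsets of $(0,\infty)$, also for $d=2$ \cite{Bur98}. So $e_\omega$ is bounded in $L^2_{loc}$ for $\lambda\lesssim1$, and (1) follows. Finally (2) follows from the bound $\|\chi R(\lambda)\chi\|\lesssim\lambda^{-1}$, $\lambda\gg1$, which holds outside any obstacle when $\chi$ vanishes on a large enough ball \cite{Bur02,CV}. The free case is classical.
\end{proof}

\subsection{Reduction to logarithmic times}

We follow the scheme of \cite{BGH,Laf22}, and give the details in order to include low frequencies in dimension two.

\begin{prop}\label{glue}
The conclusion of Theorem \ref{log} and \eqref{LE} together imply \eqref{str}.
\end{prop}

The Dirichlet heat kernel has Gaussian bounds, so the Bernstein and Littlewood--Paley inequalities hold for $P$ (see \cite{IP}). It is therefore enough to prove, for sharp $(p,q)$ and all $h>0$, that
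\[
\|u\|_{L^pL^q}\lesssim h^{-\gamma},\qquad u=U(t)\psi(hP)f,\quad\|f\|=1 .
\]
Estimates for $U(-t)$ always follow by complex conjugation. Put $\lambda=1/h$, $m(\mu)=\min(1,\mu)$ and $\alpha=\frac d2-\frac dq=\gamma+\frac1p$, so that $0<\alpha<\min(\frac32,\frac d2)$. We may assume that $B(0,R_0)$ contains the obstacles. Take $\chi=1$ on $B(0,R_0+1)$, $\tilde\chi=1$ near $\supp\chi$, and $G=[\Delta,\chi]u$. Since $h^2\Delta u$ has the same form as $u$, Proposition \ref{le} and elliptic regularity give
\begin{equation}\label{G}
\|G\|_{L^2L^2}\lesssim(1+\lambda)\,m(\lambda)^{\frac{d-1}2}.
\end{equation}

\subsubsection{Far from the obstacles}
The function $v=(1-\chi)u$ solves $\Box v=G$ in $\R^{1+d}$, and its time frequencies are of size $\lambda$. Let $v_\mu$, $\mu\in2^{\mathbb Z}$, be its Euclidean Littlewood--Paley pieces in $x$. For the finitely many $\mu\sim\lambda$ we use Duhamel's formula, the free Strichartz estimate, the dual of the free case of Proposition \ref{le} and the Christ--Kiselev lemma \cite{CK}:
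\[
\|v_\mu\|_{L^pL^q}\lesssim\lambda^\gamma+\lambda^{\gamma-1}m(\lambda)^{\frac{d-1}2}\|G\|_{L^2L^2}\lesssim\lambda^\gamma .
\]
For the other $\mu$, the symbol of $\Box$ has size $(\lambda+\mu)^2$ on the spectrum of $v_\mu$. As $G$ is compactly supported in $x$, Bernstein's inequalities in $t$ and $x$ give
\[
\|v_\mu\|_{L^pL^q}\lesssim\lambda^{\frac12-\frac1p}\,\frac{\mu^\alpha m(\mu)^{d/2}}{(\lambda+\mu)^2}\,\|G\|_{L^2L^2}.
\]
The sum of the fractions is $O(\lambda^{\alpha-2})$ if $\lambda\ge1$. If $\lambda\le1$ it is $O(\lambda^{\alpha-d/2})$, because those with $\mu\le1$ are $O(\mu^\alpha(\lambda+\mu)^{-d/2})$. With \eqref{G} we get $\|v\|_{L^pL^q}\lesssim\lambda^\gamma$.

\subsubsection{Near the obstacles, low frequencies}
For $\lambda\lesssim1$, Proposition \ref{le}, elliptic regularity and $H^2\subset L^q$ give $\|\chi u\|_{L^2L^q}\lesssim\lambda^{\frac{d-1}2}$. By Bernstein's inequality in time, $\|\chi u\|_{L^pL^q}\lesssim\lambda^{\frac d2-\frac1p}\lesssim\lambda^\gamma$.

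\subsubsection{Near the obstacles, high frequencies}\label{high}
Let $\Psi=\psi_1(hP)$, where $\psi_1=1$ near $\supp\psi$. We have $\Box(\chi u)=-G$, so the joint spectral calculus of $D_t$ and $P$ yields
\begin{equation}\label{ell}
\|(1+h^2P^2)(1-\Psi)\chi u\|_{L^2L^2}\lesssim h^2\|G\|_{L^2L^2}\lesssim h .
\end{equation}
By Bernstein's inequalities, $\|(1-\Psi)\chi u\|_{L^pL^q}\lesssim h^{\frac12-\gamma}$. It remains to bound $\tilde\chi w$, where $w=\Psi\chi u$.

Given $T>0$, let $I_j=[jT,(j+1)T]$. Let $t_j$ be a point of $I_{j-1}$ where $\|\chi u\|^2+h^2\|\chi\partial_tu\|^2$ reaches its minimum $m_j^2$, and set $g_j=h\|G\|_{L^2(I_{j-1}\cup I_j)L^2}$. As the time frequencies of $u$ are $O(1/h)$,
\begin{equation}\label{sums}
\sum_jm_j^2\lesssim T^{-1}\|\chi u\|_{L^2L^2}^2,\qquad\sum_jg_j^2\lesssim1 .
\end{equation}
For $t\in I_j$,
\begin{multline}\label{duh}
w(t)=\cos((t-t_j)P)\Psi\chi u(t_j)+\frac{\sin((t-t_j)P)}P\Psi\chi\partial_tu(t_j)\\
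-\int_{t_j}^t\frac{\sin((t-s)P)}P\Psi G(s)\,ds .
\end{multline}
Take $T=|\log h|$. We apply Theorem \ref{log} to the first two terms. For the integral we combine it with the dual of Proposition \ref{le}(2) and the Christ--Kiselev lemma. Hence $\|\tilde\chi w\|_{L^p(I_j)L^q}\lesssim h^{-\gamma}(m_j+g_j)$. By \eqref{sums} and \eqref{LE}, the sequence $m_j+g_j$ is bounded in $\ell^2\subset\ell^p$. This proves Proposition \ref{glue}.

\subsection{Reduction to the trapped set}

From now on \eqref{T} is assumed. Let $\mathcal X$ be $\overline\Omega\times(\R^d\setminus0)$, with a covector above $\partial\Omega$ identified with its reflection. Points above $\Omega$ are called \emph{interior}. Let $\Phi_t$ be the billiard flow at speed one, tangent rays going straight on. It is continuous on $\mathcal X$. The trapped set $\K$ is closed, conic and bounded in $x$.

A \emph{cut-off} is a semiclassical pseudodifferential operator $A$ of order zero, with kernel compactly supported in $\Omega\times\Omega$, such that $\WF(A)$ is a compact interior subset of $\mathcal X$ (see \cite{Zwo}). Modulo $O(h^\infty)$ we have $PA=|D|A$, and $U(t)A=U_0(t)A$ until a ray from $\WF(A)$ reaches $\partial\Omega$.

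A bounded family $f=f_h$ in $L^2(\Omega)$ is \emph{localized} if $f=\chi f+O(h^\infty)=\psi(hP)f+O(h^\infty)$ for some $\chi,\psi$. Examples are $Ag$, and $\chi\psi(hP)g$ with $\chi=1$ near the obstacles, for bounded $g$. By finite speed of propagation, $U(t)$ preserves this class. We use two classical results.

\smallskip
\noindent\textbf{(P1)} \emph{Propagation of singularities} (\cite{MS}, \cite[Ch.~XXIV]{Hor}). A localized family has a compact wave front set $\WF(f)\subset\mathcal X$. It is the usual semiclassical one in the interior, it is empty only if $f=O(h^\infty)$, and $\WF(U(t_h)f)=\Phi_t\WF(f)$ if $t_h\to t$. (This form follows from the usual one, applied to $\sum_kU(t)f_{h_k}$ for lacunary sequences $h_k$.)

\smallskip
We say that a uniformly bounded operator $B$ is \emph{microlocalized in} $V\subset\mathcal X$ if, for all bounded $f$, the families $Bf$ and $B^*f$ are localized with wave front sets in a fixed compact subset of $V$.

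\smallskip
\noindent\textbf{(P2)} \emph{Geometrical optics at transversal reflections} (\cite{Cha}, \cite[\S24.2]{Hor}). Let $A$ be a cut-off. If the rays from $\WF(A)$ have no tangency up to time $t$ and $\Phi_t\WF(A)$ is interior, then $U(t)A$ is a Fourier integral operator associated with $\Phi_t$. In particular $U(t)AU(-t)$ is a cut-off modulo $O(h^\infty)$. Next, let $\rho$ be a point of transversal reflection, and let $\sigma>0$ be small. If $B$ is microlocalized close enough to $\rho$ and $|t|$ is small enough, then
\begin{equation}\label{two}
U(t)B=U_0(t+\sigma)U(-\sigma)B+U_0(t-\sigma)U(\sigma)B+O(h^\infty)\quad\text{in }\Omega .
\end{equation}
The two terms are the incident and the reflected wave of the parametrix, both of which continue a fixed distance into the obstacle as free waves.

\begin{lem}\label{esc}
Let $B$ be microlocalized in a set whose rays all escape as $t\to+\infty$. For each $\chi$ there is $T_0$ such that $\|\chi U(t)B\|=O(h^\infty)(1+t)^2$ for $t\ge T_0$. Moreover, for each $\tau>0$,
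\begin{equation}\label{nt}
\sum_{|j|\le1/h}\|BU(j\tau)f\|^2\lesssim\|f\|^2 .
\end{equation}
This also holds if the rays all escape as $t\to-\infty$, and for any cut-off $B$ with $\WF(B)\cap\K=\emptyset$.
\end{lem}

\begin{proof}
Let $\chi_0=1$ near the obstacles and $\supp\chi$, with $\supp\chi_0\subset B(0,R)$. By compactness and (P1), there are $T_0$ and a cut-off $A$ with $\WF(A)\subset\{|x|>R,\ x\cdot\xi>0\}$ such that $U(T_0)B=AU(T_0)B+O(h^\infty)$. By non-stationary phase, $U_0(t)A$ and its derivatives are $O(h^\infty)$ on $\supp\chi_0$, uniformly in $t\ge0$. Thus $(1-\chi_0)U_0(t)A$ solves the Dirichlet problem with the Cauchy data of $U(t)A$, up to $O(h^\infty)$. Duhamel's formula gives the first claim.

Applying it to $B^*$, we get $BU(t)B^*=O(h^\infty)$ for $T_0\le t\lesssim1/h$. Taking adjoints gives the same for $-t$. So \eqref{nt} follows from $TT^*$ and Schur's test. The backward case is symmetric, and a cut-off microlocalized outside $\K$ is a sum of operators of the two kinds.
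\end{proof}

\begin{lem}\label{part}
Let $\chi=1$ near the convex hull of the obstacles. Let a neighbourhood $V_\rho$ be given for each $\rho\in\K\cap\{|\xi|\in\supp\psi\}$. Then $\chi\psi(hP)=B_0+B_1+\dots+B_{k_0}+O(h^\infty)$, where:
\begin{enumerate}
\item $B_0$ is microlocalized in $\mathcal X$ and satisfies \eqref{nt};
\item for $k\ge1$, $B_k$ is microlocalized in some $V_{\rho_k}$, and $U(t)B_kU(-t)$ is a cut-off modulo $O(h^\infty)$ whenever $|t|\le1$ and $\Phi_t(V_{\rho_k})$ is interior.
\end{enumerate}
\end{lem}

\begin{proof}
Shrink the $V_\rho$ so that $\chi=1$ on them and their rays have no tangency for $|t|\le2$. For $\rho\notin\K$ choose $V_\rho$ whose rays all escape in the same time direction. For each $\rho$ pick $t_\rho\in[0,1]$ with $\Phi_{t_\rho}\rho$ interior, and a cut-off $A_\rho$ with $\WF(A_\rho)\subset\Phi_{t_\rho}V_\rho$ which is the identity on an open neighbourhood $O_\rho$ of $\Phi_{t_\rho}\rho$.

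Cover $\{x\in\supp\chi,\ |\xi|\in\supp\psi\}$ by finitely many sets $\Phi_{-t_\rho}O_\rho$, with centres $\rho_1,\dots,\rho_{k_1}$ in this set, the trapped ones being $\rho_1,\dots,\rho_{k_0}$. Put
\[
C_k=U(-t_{\rho_k})A_{\rho_k}U(t_{\rho_k}),\qquad B_k=C_k(1-C_{k-1})\cdots(1-C_1)\chi\psi(hP).
\]
By (P1), $1-C_k$ does not enlarge wave front sets and removes from them the $k$-th set of the cover. Hence $\chi\psi(hP)-\sum B_k=(1-C_{k_1})\cdots(1-C_1)\chi\psi(hP)$ is $O(h^\infty)$, and $B_k$ is microlocalized in $V_{\rho_k}$. Lemma \ref{esc} gives (1) for $B_0=\sum_{k>k_0}B_k$. For $k\le k_0$ only transversal rays are involved, and (2) follows by applying (P2) to each factor.
\end{proof}

We can now state the estimate proved in the next two sections. Only Euclidean space-time norms appear in it.

\begin{prop}\label{key}
Let $\rho_0\in\K$, and let $0<\sigma\le1$ be such that $\Phi_t\rho_0$ is interior for $0<t\le2\sigma$. There are a neighbourhood $V$ of $\Phi_\sigma\rho_0$ and $\tau_0>0$ with the following property. If $A$ is a cut-off with $\WF(A)\subset V$, $0<\tau\le\tau_0$ and $(p,q)$ is sharp, then for some $\epsilon>0$
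\[
\sum_{0\le j\tau\le\epsilon|\log h|}\|U_0(t-\sigma)AU(j\tau)f\|^2_{L^p(-\tau,\tau)L^q(\R^d)}\lesssim h^{-2\gamma}\|f\|^2 .
\]
\end{prop}

\begin{proof}[Proposition \ref{key} implies Theorem \ref{log}]
Take $\tilde\chi=1$ on a large ball, so that $\chi U(t)\psi(hP)=\chi U(t)\tilde\chi\psi(hP)+O(h^\infty)$ for $|t|\le1$. Decompose $\tilde\chi\psi(hP)$ by Lemma \ref{part}, with the $V_\rho$ and then $\tau$ small enough for what follows. All the operators involved are polynomially bounded from $L^2$ to $L^\infty$, so remainders are $O(h^\infty)$ in $L^q$ as well. By unitarity and $\ell^2\subset\ell^p$, it suffices to show for each $k$ that
\[
\sum_{0\le j\tau\le\epsilon|\log h|}\|\chi U(t)B_kU(j\tau)f\|^2_{L^p(-\tau,\tau)L^q}\lesssim h^{-2\gamma}\|f\|^2 .
\]
For $k=0$ this follows from \eqref{nt} and the local estimate of \cite{SS95}, which for sharp pairs gives $\|\chi U(t)\psi_1(hP)g\|_{L^p(-1,1)L^q}\lesssim h^{-\gamma}\|g\|$.

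For $k\ge1$, take $\sigma$ small depending on $\rho_k$, and consider the cut-offs $A_\pm=U(\pm\sigma)B_kU(\mp\sigma)$. If $\rho_k$ is interior, $U(t)B_k=U_0(t-\sigma)A_+U(\sigma)$ modulo $O(h^\infty)$, and Proposition \ref{key} applies. If $\rho_k$ is above $\partial\Omega$, \eqref{two} adds the term $U_0(t+\sigma)A_-U(-\sigma)$. Complex conjugation reverses $t$ and $\xi$, and turns this term into one of the first kind for the reversed trapped ray. The range of $j$ can be translated, by unitarity.
\end{proof}

\section{Construction of an approximate solution}

We fix $\rho_0$ and $\sigma$ as in Proposition \ref{key}, and describe the kernel of
\[
S_T(t,s)=U_0(t-\sigma)AU(T)A^*U_0(\sigma-s),\qquad|t|,|s|\le\tau_0,
\]
for $T\ge T_1$, where $T_1\ge1$ is a large constant which may depend on $A$. The construction is that of \cite{Ika88,Bur93,Laf22}, carried out on very thin beams. A function is called \emph{moderate} if its derivatives of each order $m\ge0$ are $O(e^{C_mT})$, uniformly in all other parameters.

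\subsection{The phase functions}

By \eqref{T}, $\K$ has an open conic neighbourhood $\N$, bounded in $x$, whose closure contains no point of tangency.

\begin{lem}\label{conv}
There is an open conic neighbourhood $\N'$ of $\K$ such that $\Phi_t\N'\subset\N$ for $|t|\le2$, and every piece of ray with both ends in $\N'$ lies in $\N$.
\end{lem}

\begin{proof}
The first property holds for small $\N'$ by continuity. If the second always failed, there would be $\rho_n\notin\N$ with $|\xi_n|=1$ and $s_n,t_n\ge0$ such that $\Phi_{-s_n}\rho_n$ and $\Phi_{t_n}\rho_n$ approach $\K$. These pieces of rays stay in a fixed large ball, since a ray leaving it never returns. So we may assume $\rho_n\to\rho\notin\N$. If $s_n$ or $t_n$ has a bounded subsequence, then $\rho\in\K$ by invariance. Otherwise the whole ray of $\rho$ is bounded. Both cases are absurd.
\end{proof}

Let us recall how a front evolves along a ray in $\overline\N$, starting from a diverging sphere of radius $\ell_0\in[\sigma/2,3\sigma/2]$ (see \cite{Ika88}). Let $\mathcal B$ be its curvature form. A free flight of length $t$ multiplies tangent vectors to the front by $1+t\mathcal B$, and changes $\mathcal B$ into $\mathcal B(1+t\mathcal B)^{-1}\le1/t$. A reflection acts isometrically on these vectors. It adds to $\mathcal B$ the form $2|\omega\cdot n|\,\pi^*\mathrm{II}$, where $\omega$ is the direction of the ray, $\mathrm{II}$ is the second fundamental form of the obstacle, and $\pi$ projects $\omega^\perp$ on its tangent plane along $\omega$.

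In $\overline\N$, $|\omega\cdot n|$ is bounded below, and flights between reflections have lengths bounded above and below. So there are $\kappa_0,\kappa_1>0$ such that
\begin{equation}\label{curv}
0<\mathcal B\le\kappa_1\ \text{ always},\qquad\mathcal B\ge\kappa_0\ \text{ just after a reflection}.
\end{equation}
Fix $0<\delta\le\min(\frac\sigma4,\frac1{2\kappa_1})$ so small that, at any reflection in $\overline\N$, both segments end in the interior of the obstacle when prolonged by $\delta$. We take $\tau_0=\delta/10$. We take for $V\subset\N'$ an open conic neighbourhood of $\Phi_\sigma\rho_0$ such that $\Phi_t\overline V$ is interior for $-\sigma+\delta/4\le t\le\sigma/2$.

Fix $y\in\R^d$ and $|s|\le\tau_0$, and put $\ell_0=\sigma-s$. For $\omega\in S^{d-1}$, \emph{the ray $\omega$} means $\ell\mapsto\Phi_{\ell-\ell_0}(y+\ell_0\omega,\omega)$. Suppose that, for some $0\le T'\le T$,
\begin{equation}\label{good}
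\text{the ray $\bar\omega$ starts in $V$ and lies in $\overline\N$ for $\ell_0\le\ell\le\ell_0+T'+1$.}
\end{equation}
Let $\ell_1<\dots<\ell_n$ be its reflections inside this interval, and $\ell_{n+1}=\ell_0+T'+1$. For $\omega$ near $\bar\omega$, let $X_k(\ell,\omega)$ be the position of the ray $\omega$ after $k$ reflections, extended as an affine function of $\ell$.

\begin{lem}\label{geo}
There are $C_0,c>0$ such that, under \eqref{good}, the following holds.
\begin{enumerate}
\item Rays which are $e^{-C_0T}$-close to the ray $\bar\omega$, at an instant where the latter is in $V$, undergo the same $n$ reflections. Between two such instants, their distances in phase space change by a factor at most $e^{C_0T}$.
\item For $0\le k\le n$, $X_k$ is a moderate diffeomorphism from $[\ell_k-\delta,\ell_{k+1}+\delta]\times\{|\omega-\bar\omega|\le e^{-C_0T}\}$ onto its image. Its inverse is moderate and has bounded differential. Its Jacobian satisfies $J_k\ge ce^{c\ell}$.
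\end{enumerate}
\end{lem}

\begin{proof}
The billiard map, its inverse and the flight length are smooth on a fixed neighbourhood of the compact set of flights contained in $\overline\N$. Since $n\lesssim T$, the chain rule gives (1) and shows that $X_k$ is moderate.

By \eqref{curv}, tangent vectors to the front never shrink along the ray, and each complete flight expands them by a fixed factor. Going back by $\delta$ from the start of a segment divides them by at most $2$. As $\partial_\ell X_k$ is the unit normal to the front, $\|(DX_k)^{-1}\|\le C$ and $J_k\ge ce^{c\ell}$. Hence $X_k$ is injective on balls of radius $e^{-CT}$, with moderate inverse. Finally $X_k(\ell,\omega)=X_k(\ell',\omega')$ forces $|\ell-\ell'|\le e^{CT}|\omega-\omega'|$. For $C_0$ large, the two points then lie in one such ball.
\end{proof}

We define the phases by $\varphi_k(X_k(\ell,\omega))=\ell$. Then $\nabla\varphi_k=\partial_\ell X_k$ has length one, and $\varphi_k=\varphi_{k-1}$ on $\partial\Omega$ near the $k$-th reflection point.

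\subsection{The microlocal cut-offs}

Let $\theta=e^{-LT}$, where $L$ is fixed and large compared with $C_0$ and with the constant bounding $DX_k$. Take a maximal $\theta$-separated set $(\omega_\nu)$ in $S^{d-1}$, and a moderate partition of unity $b_\nu\ge0$ with $b_\nu$ supported in $|\omega-\omega_\nu|\le2\theta$. Let $\psi_1(|\xi|)=1$ near $\WF(A)$, and put
\[
\beta_\nu(\xi)=\psi_1(|\xi|)\,b_\nu(\xi/|\xi|),\qquad S_\nu=\beta_\nu(hD)S_T(t,s).
\]

We call \emph{negligible} a term which is $O(h^de^{CT})$ in $L^2$. After applying $\beta_\nu(hD)$, it is $O(he^{CT})$ in $L^\infty$. All expansions below are stopped at a fixed order, large enough for the remainder to be negligible. We often use the expansion
\begin{equation}\label{pdo}
b(x,hD)\big(e^{i\lambda\varphi/h}a\big)\sim e^{i\lambda\varphi/h}\Big(b(x,\lambda\nabla\varphi)\,a+\sum_{j\ge1}h^ja_j\Big).
\end{equation}
If $b,\varphi,a$ are moderate, so are the $a_j$. They are supported where $x\in\supp a$ and $(x,\lambda\nabla\varphi)\in\supp b$.

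Stationary phase on the sphere in the Fourier integral for $\psi_1(h|D|)U_0(\ell_0)\delta_y$, followed by \eqref{pdo}, gives up to a negligible term
\begin{equation}\label{init}
h^{\frac{d+1}2}A^*U_0(\ell_0)\delta_y=\sum_\mu\int w_{\mu,\lambda}\,d\lambda,\qquad w_{\mu,\lambda}=e^{i\lambda(|x-y|-\ell_0)/h}a_\mu(x,\lambda).
\end{equation}
Here $\lambda\in\supp\psi_1$, and $a_\mu$ is uniformly bounded, moderate in $(x,\lambda)$, and supported in
\[
\{x=y+\ell\omega:\ |\ell-\ell_0|\le\theta,\ |\omega-\omega_\mu|\le2\theta\}.
\]
Indeed, we have inserted the partition $b_\mu(\omega)$, and removed the region $|\ell-\ell_0|\ge\theta/2$ by integrations by parts in $\lambda$. For $T_1$ large, only indices $\mu$ whose ray $\omega_\mu$ starts in $V$ occur.

\subsection{Approximation of the solution}

\subsubsection{Reflections on the obstacles}
Assume \eqref{good} with $\bar\omega=\omega_\mu$. We claim that in $\Omega$, for $0\le t\le T'$ and up to a negligible term,
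\begin{equation}\label{wkb}
U(t)w_{\mu,\lambda}=\sum_{k=0}^n(-1)^ke^{i\lambda(\varphi_k-\ell_0-t)/h}\sum_jh^ja_{k,j}(t,x,\lambda),
\end{equation}
where the $k$-th term is kept only while $\ell_k-\frac\delta2\le\ell_0+t\le\ell_{k+1}+\frac\delta2$. The amplitudes solve
\[
(2\partial_t+2\nabla\varphi_k\cdot\nabla+\Delta\varphi_k)\,a_{k,j}=(i\lambda)^{-1}\Box a_{k,j-1},\qquad a_{k,-1}=0,
\]
with $a_{0,0}=a_\mu$ and $a_{0,j}=0$ ($j\ge1$) at $t=0$, and $a_{k,j}=a_{k-1,j}$ on $\partial\Omega$ at the $k$-th reflection.

In the coordinates $(\ell,\omega)$ the transport operator is $2J_k^{-1/2}(\partial_t+\partial_\ell)J_k^{1/2}$, and $J_k=J_{k-1}$ at the reflection. So $J_k^{1/2}a_{k,j}$ is obtained by a single integration along the broken ray. By Lemma \ref{geo} and induction on $j$, the $a_{k,j}$ are moderate, and
\begin{equation}\label{amp}
|a_{k,0}|\lesssim e^{-ct},\qquad\supp a_{k,j}\subset\{|\ell-\ell_0-t|\le\theta,\ |\omega-\omega_\mu|\le2\theta\}.
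\end{equation}
In particular, for $L$ large, each term lives within $e^{-T}$ of its central ray in phase space.

A term is inside an obstacle when it is switched on or off, so the right side of \eqref{wkb} is smooth in $\overline\Omega$. It vanishes on $\partial\Omega$, and it solves the wave equation to high order. At $t=0$ it also satisfies $(\partial_t+i|D|)w=0$ to high order, because $\Box=(\partial_t-i|D|)(\partial_t+i|D|)$ and, by \eqref{pdo}, the first factor is elliptic on expansions with this phase. Duhamel's formula now gives \eqref{wkb}.

\subsubsection{The beams which leave}

\begin{lem}\label{leave}
The term $AU(T)w_{\mu,\lambda}$ is negligible unless the ray $\omega_\mu$ satisfies \eqref{good} with $T'=T$ and is in $V$ at $\ell=\ell_0+T$.
\end{lem}

\begin{proof}
If \eqref{good} holds with $T'=T$, the claim follows from \eqref{wkb} and \eqref{pdo}. Otherwise the ray first leaves $\N$ at $\ell_0+t_*$, with $2<t_*\le T+1$. By Lemma \ref{conv}, it stays outside $\N'$ from $\ell_0+t_*-2$ on.

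By strict convexity and compactness, there is $c_1>0$ such that every piece of ray of length one has a point at distance at least $c_1$ from $\partial\Omega$. So for some $T'\in[t_*-2,t_*-1]$, the ray belongs at $\ell_0+T'$ to
\[
\mathcal C=\{\rho\in\overline\N:\ d(x,\partial\Omega)\ge c_1,\ \Phi_t\rho\notin\N'\text{ for all }t\ge0\}.
\]
The set $\mathcal C\cap\{|\xi|\in\supp\psi_1\}$ is compact and independent of $T,y,s,\mu$. Its forward rays avoid $\WF(A)$. They escape, since a bounded forward ray accumulates on $\K$. Both properties persist in a neighbourhood. Let $B$ be a cut-off microlocalized there and equal to the identity near this set. By (P1) and Lemma \ref{esc}, $\|AU(t)B\|=O(h^\infty)(1+t)^2$ for all $t\ge0$. By \eqref{wkb} and \eqref{pdo}, $(1-B)U(T')w_{\mu,\lambda}$ is negligible. We conclude by writing $U(T)=U(T-T')U(T')$.
\end{proof}

\subsection{Decay estimates}

\begin{prop}\label{ker}
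Uniformly in $y$, $\nu$, $|t|,|s|\le\tau_0$ and $T\ge T_1$,
\begin{align}
h^{\frac{d+1}2}|S_\nu\delta_y(x)|&\le Ce^{-cT}+he^{CT},\label{k1}\\
h^{\frac{d+1}2}|S_\nu\delta_y(x)|&\le e^{CT}\Big(h+\sum_\mu\frac{\mathbf 1_{F_\mu}(x)}{1+|t-\phi_\mu(x)|/h}\Big).\label{k2}
\end{align}
The sum has at most $e^{CT}$ terms. The sets $F_\mu$ are compact, the functions $\phi_\mu$ are $1$-Lipschitz on $\R^d$, neither depends on $t$, and $|\nabla\phi_\mu-\omega_\nu|\le2\theta$ on $F_\mu$.
\end{prop}

\begin{proof}
Consider an index $\mu$ not discarded by Lemma \ref{leave}. Let $X^\mu,\varphi^\mu$ be the map and the phase of the segment $[\ell_k,\ell_{k+1}]$ containing $\ell_0+T$. By the choice of $V$, $\ell_k\le T-s+\delta/4$. So $X^\mu$ is defined down to $\ell=T-4\tau_0$.

We apply $A$ to \eqref{wkb} by \eqref{pdo}. We then apply $U_0(t-\sigma)$ by solving the transport equations backwards with the same phase, and finally $\beta_\nu(hD)$ by \eqref{pdo}. With \eqref{init}, this gives
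\[
h^{\frac{d+1}2}S_\nu\delta_y(x)=\sum_\mu\int e^{i\lambda(\varphi^\mu(x)-T-t+s)/h}\big(a^0_{\mu\nu}+ha^1_{\mu\nu}\big)(t,x,\lambda)\,d\lambda+O(he^{CT}).
\]
The amplitudes are moderate, and $|a^0_{\mu\nu}|\lesssim J_k^{-1/2}\lesssim e^{-cT}$. On their support,
\begin{equation}\label{sup}
\begin{gathered}
x=X^\mu(\ell,\omega),\qquad|\ell-T-t+s|\le\theta,\\
|\omega-\omega_\mu|\le2\theta,\qquad|\nabla\varphi^\mu(x)-\omega_\nu|\le2\theta .
\end{gathered}
\end{equation}

To get \eqref{k1} we show that, given $(t,x,\nu)$, only $O(1)$ indices $\mu$ satisfy \eqref{sup}. Let $(\mu,\ell,\omega)$ and $(\mu',\ell',\omega')$ both satisfy it. The lines carrying the last segments of the rays $\omega$ and $\omega'$ pass through $x$, with directions $4\theta$-close, and $|\ell-\ell'|\le2\theta$. So these rays are $C\theta$-close at $\ell_0+T$. By Lemma \ref{geo}(1), they have undergone the same reflections, and $|\omega-\omega'|\le C\theta e^{C_0T}$. For $L$ large, $(\ell',\omega')$ is thus in the domain of $X^\mu$, and $X^\mu(\ell',\omega')=x$. Injectivity gives $\omega=\omega'$. Hence $|\omega_\mu-\omega_{\mu'}|\le4\theta$, as required.

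For \eqref{k2}, integrate by parts once in $\lambda$. We take $\phi_\mu=\varphi^\mu-T+s$, and for $F_\mu$ the set of points $X^\mu(\ell,\omega)$ with $|\ell-T|\le3\tau_0$ which satisfy the second line of \eqref{sup}. The domain of $\varphi^\mu$ contains the $ce^{-C_0T}$-neighbourhood of the segment $X^\mu([T-3\tau_0,T+3\tau_0],\omega_\mu)$. This neighbourhood is convex, and contains $F_\mu$ for $L$ large. So $\phi_\mu$ is $1$-Lipschitz there, and has a $1$-Lipschitz extension to $\R^d$.
\end{proof}

\section{Proof of the main result}

Fix $s$, and view $S_T$ and $S_\nu$ as operators from functions on $\R^d$ to functions on $(-\tau_0,\tau_0)\times\R^d$. Let $r=\frac{2(d+1)}{d-1}$, so that $(r,r)$ is sharp, and $\mathsf h=h^{-\frac{d+1}2}$. We will show that, for some $\epsilon,c>0$,
\begin{equation}\label{Lr}
\|S_Tg\|_{L^r}\lesssim\mathsf h^{1-\frac2r}e^{-cT}\|g\|_{L^{r'}},\qquad T_1\le T\le\epsilon|\log h| .
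\end{equation}
We have $S_T=\sum S_\nu+O(h^\infty)$. Write $\nu\not\sim\nu'$ if $|\omega_\nu-\omega_{\nu'}|\ge6\theta$. Comparing each term with the largest one, as in \cite{BG}, we get pointwise
\begin{equation}\label{bn}
\Big|\sum_\nu S_\nu g\Big|\le C\max_\nu|S_\nu g|+\sum_{\nu\not\sim\nu'}|S_\nu g\,S_{\nu'}g|^{1/2}.
\end{equation}

\subsection*{The parallel waves}
By Plancherel's theorem, $g\mapsto(S_\nu g)_\nu$ is bounded from $L^2$ to $\ell^2L^2$. By \eqref{k1}, its norm from $L^1$ to $\ell^\infty L^\infty$ is $O(\mathsf he^{-cT})$ if $\epsilon$ is small. By the Riesz--Thorin theorem, with a smaller $c$,
\begin{equation}\label{par}
\big\|\max_\nu|S_\nu g|\big\|_{L^r}\le\Big(\sum_\nu\|S_\nu g\|_{L^r}^r\Big)^{1/r}\lesssim\mathsf h^{1-\frac2r}e^{-cT}\|g\|_{L^{r'}} .
\end{equation}

\subsection*{The transversal waves}

\begin{lem}\label{flux}
Let $\nu\not\sim\nu'$. Let $\phi$ be $1$-Lipschitz on $\R^d$, with $|\nabla\phi-\omega_\nu|\le2\theta$ on a compact set $F$. If $v=U_0(t)v_0$ and $\hat v_0$ is supported in $\supp\beta_{\nu'}(h\,\cdot)$, then
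\[
\|v(\phi(x),x)\|_{L^2(F)}\le\theta^{-1}\|v_0\| .
\]
\end{lem}

\begin{proof}
Let $M$ be the best constant in this inequality. It is finite by Bernstein's inequality. Truncating $\phi$, we may assume that it is bounded. For a smooth free wave $w$ of finite energy, the flux of energy through the graph $t=\phi(x)$ equals the total energy:
\[
\int\Big(|\nabla w+\partial_tw\nabla\phi|^2+(1-|\nabla\phi|^2)|\partial_tw|^2\Big)(\phi(x),x)\,dx=\|\nabla w(0)\|^2+\|\partial_tw(0)\|^2 .
\]
Let $e$ be the unit vector in the direction of $\omega_{\nu'}-\omega_\nu$. On $v$, the operator $e\cdot(\nabla+\omega_\nu\partial_t)$ acts as the multiplier $i|\xi|\,e\cdot(\xi/|\xi|-\omega_\nu)$, whose modulus is at least $4\theta|\xi|$ on the spectrum of $v_0$. Thus $v=e\cdot(\nabla+\omega_\nu\partial_t)w$, where $w$ is a wave of the same kind and $\|\nabla w(0)\|=\|\partial_tw(0)\|\le\|v_0\|/(4\theta)$. Now
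\[
v=e\cdot(\nabla w+\partial_tw\nabla\phi)+e\cdot(\omega_\nu-\nabla\phi)\,\partial_tw .
\]
We bound the first term by the flux identity, and the second by the definition of $M$. This gives $M\le\frac{\sqrt2}{4\theta}+\frac M2$.
\end{proof}

Let $\nu\not\sim\nu'$. Multiply \eqref{k2} by $S_{\nu'}g'$, and substitute $t=\phi_\mu(x)+t'$ in the $\mu$-th term. Lemma \ref{flux} applies to each graph $\phi_\mu+t'$, and $\int(1+|t'|/h)^{-2}dt'=2h$. Hence $\|S_\nu\delta_y\,S_{\nu'}g'\|_{L^2}\le\mathsf h\,h^{1/2}e^{CT}\|g'\|$.

By Minkowski's inequality, the bilinear map $(g,g')\mapsto S_\nu g\,S_{\nu'}g'$ has norm at most $\mathsf h\,h^{1/2}e^{CT}$ from $L^1\times L^2$ to $L^2$. By symmetry the same holds on $L^2\times L^1$, and so on $L^{4/3}\times L^{4/3}$ by interpolation. Its norm is also $O(1)$ from $L^2\times L^2$ to $L^1$, and $O(\mathsf h^2)$ from $L^1\times L^1$ to $L^\infty$. We interpolate with the first of these bounds if $r\le4$, and with the second if $r>4$. For some $\eta>0$ depending only on $d$, we get
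\begin{equation}\label{tra}
\big\||S_\nu g\,S_{\nu'}g|^{1/2}\big\|_{L^r}\le\mathsf h^{1-\frac2r}h^\eta e^{CT}\|g\|_{L^{r'}} .
\end{equation}

\subsection*{Conclusion}
There are at most $e^{CT}$ pairs $(\nu,\nu')$, and $h^\eta e^{CT}\le e^{-T}$ if $\epsilon$ is small. So \eqref{bn}, \eqref{par} and \eqref{tra} give \eqref{Lr}.

Let $Wf=U_0(t-\sigma)Af$, $|t|<\tau$. Then $WU(T)W^*F=\int S_T(t,s)F(s)\,ds$. For every sharp pair and every $T$, the free Strichartz estimates give
\[
\|WU(T)W^*\|_{L^{p'}L^{q'}\to L^pL^q}\lesssim h^{-2\gamma}=\mathsf h^{1-\frac2q}.
\]
For $(p,q)=(r,r)$ and $|T|\le\epsilon|\log h|$, \eqref{Lr} and duality improve this by a factor $e^{-c|T|}$. The points $(\frac1p,\frac1q)$ with $(p,q)$ sharp form an open segment. By interpolation, the improvement holds for every sharp pair, with $c>0$ depending on the pair. The norms of the operators $WU((j-k)\tau)W^*$ are therefore summable in $j-k$, and $TT^*$ with Schur's test proves Proposition \ref{key}.

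Theorem \ref{log} follows. With Propositions \ref{le} and \ref{glue}, it gives Theorem \ref{main}(c). When $d=2$, \eqref{ecl} implies both \eqref{T} and, by \cite[\S1.2]{Vac2}, \eqref{res}. This proves Theorem \ref{main}(a).

\section{Trapped rays in an affine subspace}

We now prove Theorem \ref{flat}. With Theorem \ref{log} and Proposition \ref{glue}, it gives Theorem \ref{main}(b). Only the instability in the directions normal to $E$ is used, so the size of the trapped set inside $E$ plays no role. The method, an escape function of logarithmic size at the scale $h^{1/2}$, comes from works on hyperbolic orbits and normally hyperbolic trapping without boundary \cite{BZ,WZ,NZ}.

Write $x=(x',z)$ with $E=\{z=0\}$. Let $\zeta$ be dual to $z$, and $Z=(z,\zeta)$. Let $n$ be the unit normal pointing into $\Omega$, with $z$-component $n_z$. Along a ray,
\begin{equation}\label{mono}
\begin{gathered}
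\tfrac d{dt}(z\cdot\zeta)=|\zeta|^2/|\xi|\quad\text{during a flight},\\
z\cdot\zeta\ \text{ jumps by }\ 2|\xi\cdot n|\,z\cdot n_z\quad\text{at a reflection}.
\end{gathered}
\end{equation}

\subsection{Escape functions}

We work in a small neighbourhood of $\K$, with $|\xi|$ in a compact interval of $(0,\infty)$. By \eqref{T}, the maps $\Phi_t$ into the interior are charts for a smooth structure there. Let $H$ be the generator of the flow.

By assumption $n_z$ vanishes on $E\cap\partial\Omega$ near the trapped rays, and there the $z$-directions are tangent to $\partial\Omega$. Taylor's formula gives
\[
|n_z|\le C|z|,\qquad z\cdot n_z=\mathrm{II}(z,z)+O(|z|^3)\ge c|z|^2 .
\]
In particular $|Z\circ\Phi_t|\sim|Z|$ for bounded $t$. Let $0\le\vartheta\in C_c^\infty(\R)$ equal $1$ on an interval longer than twice the diameter of $\bigcup\Theta_i$, and set
\[
Q=\int\vartheta(t)\,(z\cdot\zeta)\circ\Phi_t\,dt,\qquad Y=\int\vartheta(t)\,|Z|^2\circ\Phi_t\,dt .
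\]
These functions are smooth, because reflection times are. Moreover $HQ$ is the integral of $\vartheta$ against the positive measure $d(z\cdot\zeta)$ described in \eqref{mono}, and $\{\vartheta=1\}$ contains a reflection and a flight. Hence
\[
Y\sim|Z|^2,\qquad|Q|\le Y,\qquad cY\le HQ\le CY,\qquad|HY|\le CY .
\]

Let $F$ be smooth and nondecreasing, with $F'=1$ on $[-1,1]$ and $F'=0$ outside $[-2,2]$. Let $0\le\beta\le1$ be smooth, supported in $[-1,1]$ and equal to $1$ on $[0,\frac12]$. For $0<r\le1$ and a small fixed $\epsilon_0>0$, put
\[
q_r=\frac Q{r^2+\epsilon_0Y},\qquad g_r=F(q_r),\qquad b_r=\frac Y{r^2}\,\beta\Big(\frac Y{r^2}\Big).
\]
Since $|q_r|\le2$ where $F'(q_r)\ne0$, and $|q_r|\le1$ where $b_r\neq0$,
\begin{equation}\label{Hg}
Hg_r=F'(q_r)\,\frac{HQ-\epsilon_0q_rHY}{r^2+\epsilon_0Y}\ge c\,b_r .
\end{equation}
Let $\mathcal S_r$ be the class of symbols with $|\partial^\alpha a|\le C_\alpha r^{-|\alpha|}$. As $Q,Y,HQ,HY$ are smooth and $O(|Z|^2)$, the functions $g_r$, $Hg_r$, $b_r$ belong to $\mathcal S_r$ uniformly in $r$.

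\subsection{The commutator estimate}

Let $\kappa\ge0$ be the product of a function of $|\xi|$, equal to $1$ near $\supp\psi$, and of a homogeneous function equal to $1$ near $\K$. We take its support compact and so close to $\K$ that the above holds and $Y\le\frac18$ there. Note that $H\kappa=0$ near $\K$. Take a partition of unity $\chi_k\ge0$ near $\supp\kappa$, and times $t_k$ with $\Phi_{t_k}(\supp\chi_k)$ interior. For $a$ supported in $\supp\kappa$, define
\[
\Op(a)=\sum_kU(-t_k)\big((\chi_ka)\circ\Phi_{-t_k}\big)^wU(t_k),
\]
where $a^w$ is the semiclassical Weyl quantization, cut off inside $\Omega$. For real $a\in\mathcal S_r$ and $r\ge h^{1/2}$, $\Op(a)$ is uniformly bounded, and:
\begin{enumerate}
\item[(i)] $\Op(a)\ge-Ch^2r^{-4}$ if $a\ge0$;
\item[(ii)] $\Op(a)=a^w+O(h^{1/2})$ if $a$ is supported in a fixed compact interior set;
\item[(iii)] $i[P,\Op(a)]=\Op(Ha)+O(h^{1/2})$ if also $Ha\in\mathcal S_r$.
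\end{enumerate}
Boundedness and (i) are the Calder\'on--Vaillancourt and Fefferman--Phong inequalities, after rescaling $h$ to $h/r^2$. For the rest, recall that the Weyl product of $a$ with a fixed symbol $p$ has an expansion in powers of $h/r$, and that $\frac ih[p^w,a^w]=\{p,a\}^w+O(h^2r^{-3})$. As a result, Egorov's theorem holds in $\mathcal S_r$ with an error $O(h^{1/2})$; see \cite[\S3]{SZ}. By (P2), $\Op(a)$ is thus independent of the charts up to $O(h^{1/2})$. This is (ii), and it reduces (iii) to the commutator formula with $p=|\xi|$.

\begin{lem}\label{fin}
For all $\chi,\psi$ there is $C$ such that, for every $\Lambda\ge1$, $T=\Lambda^2|\log h|$ and $h$ small depending on $\Lambda$,
\[
\int_0^T\|\chi U(t)\psi(hP)f\|^2dt\le C\,\frac T\Lambda\,\|f\|^2 .
\]
\end{lem}

\begin{proof}
Constants below do not depend on $\Lambda$. Let $r_0=(\Lambda h)^{1/2}$, and let $r$ run over the $O(|\log h|)$ numbers $2^jr_0\le1$, $j\ge0$. Then $\sum b_r\in\mathcal S_{r_0}$, and $\sum b_r\ge c\min(1,|Z|^2/r_0^2)$ on $\supp\kappa$. Let $e$ be a fixed real symbol with compact interior support in $\{\kappa=1\}$, and
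\[
m=\arctan^2(z_1/r_0)+\arctan^2(\zeta_1/r_0).
\]
We have $e^2m\le C\kappa\sum b_r$. We apply (i) to this inequality, and to \eqref{Hg} multiplied by $\kappa$. Using (ii), (iii) and $\sum h^2r^{-4}\le2\Lambda^{-2}$, we get
\begin{equation}\label{com}
e^wm^we^w\le C\sum_r\Big(i[P,\Op(\kappa g_r)]-\Op(g_rH\kappa)\Big)+\frac C{\Lambda^2}+Ch^{1/2}|\log h| .
\end{equation}

The product of the projections $\mathbf 1_{|z_1|\le\sqrt h}$ and $\mathbf 1_{|hD_{z_1}|\le\sqrt h}$ has Hilbert--Schmidt norm $\sqrt{2/\pi}<1$ on $L^2(\R)$. So the sum of the complementary projections is at least $1-\sqrt{2/\pi}$, and $m^w\ge c/\Lambda$.

We test \eqref{com} on $U(t)f$ and integrate over $[0,T]$. Each commutator is a time derivative, and contributes $O(\|f\|^2)$. The symbols $g_rH\kappa$ are supported in a fixed compact set disjoint from $\K$. So we may insert on both sides of their Weyl quantizations fixed cut-offs microlocalized outside $\K$. By \eqref{nt}, averaged over the origin of time, each $\Op(g_rH\kappa)$ also contributes $O(\|f\|^2)$. Hence, for small $h$,
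\[
\int_0^T\|e^wU(t)f\|^2dt\le C\Big(\Lambda|\log h|+\frac T\Lambda\Big)\|f\|^2=2C\,\frac T\Lambda\,\|f\|^2 .
\]

Finally, enlarge $\chi$ and apply Lemma \ref{part}, with each $V_\rho$ so small that $\Phi_tV_\rho$ is interior and contained in $\{\kappa=1\}$ for some $|t|\le1$. The term $B_0$ contributes $O(\|f\|^2)$ by \eqref{nt}. For $k\ge1$ we have $\|B_kg\|\lesssim\|e^wU(t)g\|+O(h^\infty)\|g\|$ for such a $t$ and a suitable $e$, and the last estimate applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
We use the notation of \S\ref{high}, now with $T=\Lambda^2|\log h|$. The integral in \eqref{duh} is $O(g_j)$ in $L^\infty L^2$, by the dual of Proposition \ref{le}(2). Lemma \ref{fin} applies to the other two terms. Thus
\[
\|\tilde\chi w\|^2_{L^2(I_j)L^2}\le C\,\frac T\Lambda\,m_j^2+CTg_j^2 .
\]
Summing over $j$ and using \eqref{sums} and \eqref{ell},
\[
\|\chi u\|^2_{L^2L^2}\le\frac C\Lambda\|\chi u\|^2_{L^2L^2}+CT,
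\]
with $C$ independent of $\Lambda$. The left side is finite for each $h$, by Proposition \ref{le}(1). Taking $\Lambda$ large gives \eqref{LE}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sym}]
Let $E$ be the hyperplane of symmetry, or the line of the centres. Each obstacle is invariant under $z\mapsto-z$. So $n_z=0$ where $z=0$, and $z\cdot n_z>0$ elsewhere by strict convexity. By \eqref{mono}, $|z|^2$ is a convex function of time along every ray. On a trapped ray it is therefore constant. Such a ray has a non-tangential reflection, where the jump in \eqref{mono} must vanish, so $z=0$. Thus the trapped rays lie in $E$. Condition \eqref{T} follows from \eqref{ecl} in the first case. It is clear in the second, since $E$ meets the spheres normally. Theorem \ref{main}(b) applies.
\end{proof}

\end{document}
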